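\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\g}{\mathfrak{g}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Cd}{\mathcal{C}^{\triangledown}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
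\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}

\title{Quantum duality and Vinberg's problem\\ for arbitrary Lie
algebras\footnote{{\it MSC\,2020:} Primary 17B35, 17B63; Secondary 17B69,
17B80. {\it Keywords:} argument shift method, quantum duality principle,
critical level.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve Vinberg's lifting problem for every finite dimensional Lie algebra
$\g$ in characteristic zero and every regular $\mu\in\g^*$: the shifts along
$\mu$ of all invariants of $\g$, polynomial or formal, are the symbols of
pairwise commuting elements of $U(\g)$. If the algebra of shifts is polynomial,
or maximal Poisson commutative, it is exactly the graded algebra of a
commutative subalgebra of $U(\g)$. The commuting elements come from
restricting Drinfeld's functor to a quantum algebra of invariants, after an
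idea of Ciccoli and Gavarini. The existence of that algebra is a local form of
the Feigin--Frenkel theorem, which we prove for all $\g$.
\end{abstract}

\section{Introduction}

The argument shift method of Mishchenko and Fomenko \cite{MF} produces
commuting Hamiltonians on the dual of any finite dimensional Lie algebra $\g$.
One fixes a point $\mu\in\g^*$, normally a regular one, and differentiates the
invariant polynomials repeatedly along $\mu$. The derivatives generate a
Poisson commutative subalgebra $\cA_\mu$ of $S(\g)$. A general Lie algebra may
have few invariant polynomials, so one also uses the Taylor coefficients of the
formal invariants at $\mu$. These generate a larger Poisson commutative algebra
$\cF_\mu$, see \cite{BZ}.

Vinberg \cite{Vi} raised, for semisimple $\g$, the problem of lifting the shifts
to commuting elements of $U(\g)$, and he lifted the quadratic ones. After the
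work of Nazarov and Olshanski \cite{NO} and of Tarasov \cite{Ta} in classical
types, the semisimple case was solved by Rybnikov \cite{Ry} and by Feigin,
Frenkel and Toledano Laredo \cite{FFT}. Their solution rests on the
Feigin--Frenkel description \cite{FF} of the centre of the affine vertex algebra
at the critical level.

The same problem, under the same name, has since been studied for other Lie
algebras, one family at a time. Arakawa and Premet \cite{AP} solved it for a
large class of centralizers of nilpotent elements, and Molev \cite{Mo} described
the critical centre for Takiff algebras. For arbitrary $\g$, Yakimova \cite{Ya}
proved that $U(\g)$ has a commutative subalgebra of the largest possible
transcendence degree. Her algebra comes from an inductive reduction to the
reductive case, and is not designed to lift the shifts of $\g$. To our
knowledge, the problem for a general Lie algebra has remained open.

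We approach it through the quantum duality principle. Drinfeld \cite{Dr}
observed that a quantized algebra of formal functions becomes a quantized
enveloping algebra when its augmentation ideal is divided by $\hbar$. Ciccoli and
Gavarini \cite{CG1,CG2} showed that this operation can be restricted to the
subalgebra which quantizes a Poisson quotient, and that the outcome specializes
to the enveloping algebra of a conormal Lie algebra. What matters for us is that
the input is formal, while each coefficient of the output is a finite element of
an enveloping algebra. So we do not need a global centre, nor any hypothesis on
the invariant polynomials of $\g$. A centre in the formal neighbourhood of one
point is enough.

In this paper we show that such a centre always exists, and we deduce that
{\sl for every $\g$ and every regular $\mu$ there is a canonical commutative
subalgebra $\cQ_\mu$ of $U(\g)$ with
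$\gr\cQ_\mu\supseteq\cF_\mu\supseteq\cA_\mu$}. The point to which we apply the
duality is the constant arc at $\mu$, and the quotient is that of the space of
arcs in $\g^*$ by the coadjoint action of $\g[[t]]$. At the generic point of
$\g^*$ we quantize this quotient by free fields, using a family of solvable
polarizations. The rescaled equations for the centre are a recursion between
finite dimensional spaces, and this lets us pass from the generic point to every
regular one.

The result has two limits. It says nothing about singular $\mu$. Moreover, we
obtain a commutative algebra whose symbols are {\sl exactly\/} $\cA_\mu$ (or
$\cF_\mu$) only if the latter is polynomial or maximal Poisson commutative; in
general $\gr\cQ_\mu$ might be larger. On the other hand, the construction is
effective and extends to Gaudin models, see Section 5.

\section{The classical setting}

\subsection{Formal invariants and shifts}

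Let $\Bbbk$ be a field of characteristic zero and $\g$ a finite dimensional Lie
algebra over $\Bbbk$. For $\mu\in\g^*$, let $\g_\mu$ be the radical of the form
$\mu([\ ,\ ])$. The least value of $\dim\g_\mu$ is the {\sl index\/} $\ell$, and
$\mu$ is {\sl regular\/} if it attains this value. We write $\dim\g=2m+\ell$.

We view $\widehat S(\g)=\prod_j S^j(\g)$ as the algebra of functions on the
formal neighbourhood of $\mu$, with $x\in\g$ standing for
$\xi\mapsto(\xi-\mu)(x)$. Then $x\in\g$ acts by the continuous derivation
\begin{equation}\label{clact}
 x'\longmapsto [x,x']+\mu([x,x'])\qquad(x'\in\g).
\end{equation}
Let $\cC_\mu\subseteq\widehat S(\g)$ be the algebra of invariants. The lowest
homogeneous term of an invariant is killed by the constant derivations
$x'\mapsto\mu([x,x'])$, so it lies in $S(\g_\mu)$.

\begin{definition}
{\it (a)} $\cA_\mu$ is the subalgebra of $S(\g)$ generated by the derivatives
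$\partial_\mu^jf$, for $f\in S(\g)^\g$ and $j\ge0$.

{\it (b)} $\cF_\mu$ is the subalgebra of $S(\g)$ generated by the homogeneous
components of the elements of $\cC_\mu$.
\end{definition}

Taylor's formula, applied to homogeneous invariants, gives
$\cA_\mu\subseteq\cF_\mu$.

\subsection{Semi-invariants}

For the rest of Section 2, $\Bbbk$ is algebraically closed. Fix a faithful
representation of $\g$. Let $\tG$ be the smallest algebraic group whose Lie
algebra $\tg$ contains $\g$. It is connected, and $[\tg,\tg]=[\g,\g]$ by
Chevalley's theorem. In particular $\tG$ acts on $\g$.

\begin{lemma}\label{semi}
Every non-zero $\tG$--stable ideal $\mathcal I$ of $S(\g)$ contains a non-zero
semi-invariant of $\tG$.
\end{lemma}

\begin{proof}
Assume first that $\g=\tg$. By Rosenlicht's theorem there are $\ell$
algebraically independent rational invariants $f_1,\dots,f_\ell$. Let $\omega$ be
the contraction of a constant volume form on $\g^*$ with the $m$--th exterior
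power of the Poisson bivector. This is a semi-invariant polynomial $\ell$--form.
It vanishes at singular points, and at a regular point $\xi$ it spans
$\bigwedge^\ell\g_\xi$. As $df_i(\xi)\in\g_\xi$, we have
\[ \omega=q\,df_1\wedge\dots\wedge df_\ell \]
for a rational semi-invariant $q$. Since $\tG$ is connected and $S(\g)$ is
factorial, the numerator and denominator of a rational semi-invariant are
semi-invariants. So there is a semi-invariant $e\ne0$ such that $q^{\pm1}$ and the
$f_i$ are regular on $X=\{e\neq0\}$.

By generic smoothness, a non-zero polynomial $P$ vanishes on the critical values
of $f=(f_i)\colon X\to\mathbb A^\ell$. After multiplying $e$ by the numerator of
$P(f)$, the form $\omega$ has no zero on $X$. Thus all orbits in $X$ have
dimension $2m$. Let $Y\neq\g^*$ be the zero set of $\mathcal I$. The fibres of $f$
on $Y\cap X$ are unions of orbits, so $f(Y\cap X)$ is not dense in
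$\mathbb A^\ell$. Take a polynomial $P'\ne0$ vanishing on it. For large $r$ the
function $e^rP'(f)$ is a polynomial semi-invariant vanishing on $Y$, and one of
its powers lies in $\mathcal I$.

In general, the first part gives a non-zero semi-invariant in
$\mathcal I\,S(\tg)$. Every $\lambda\in\tg^*$ vanishing on $\g$ is fixed by $\tG$,
so $\partial_\lambda$ commutes with $\tG$; it also preserves
$\mathcal I\,S(\tg)$. Apply such derivations for as long as the result can be kept
non-zero. We end with a semi-invariant in
$S(\g)\cap\mathcal I\,S(\tg)=\mathcal I$.
\end{proof}

\subsection{Polarizations at the generic point}

Let $\K$ be an algebraic closure of $\Bbbk(\g^*)$, put $\g_\K=\g\otimes\K$, and
let $\eta\in\g_\K^*$ be the {\sl generic point}, $\eta(x)=x\in\K$. It lies in
every non-empty open set defined over $\Bbbk$, so it is regular.

A {\sl polarization\/} of a linear form $\nu$ is a Lie subalgebra which is a
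maximal isotropic subspace for $\nu([\ ,\ ])$. We use the following theorem of
Duflo: {\sl over an algebraically closed field of characteristic zero, every
regular form on a finite dimensional Lie algebra has a solvable polarization\/}
(see \cite{Di}, 1.12.16--17).

\begin{lemma}\label{pol}
The form $\eta$ has a solvable polarization $\p\subseteq\g_\K$ with the following
property. If $\alpha_1,\dots,\alpha_m$ are the weights of $\p$ in $\g_\K/\p$,
counted with multiplicity, then its weights in $\p$ are
$-\alpha_1,\dots,-\alpha_m$ and $\ell$ zeros.
\end{lemma}

\begin{proof}
Let $\Omega\subseteq\g^*$ be the $\tG$--stable open set of those $\nu$ for which
both $\g\cdot\nu$ and $\tg\cdot\nu$ have maximal dimension. By Lemma \ref{semi},
some semi-invariant $e\neq0$ vanishes outside $\Omega$. Write
$\{x,e\}=\chi(x)e$ for $x\in\g$, and put $\g'=\ker\chi$. The restriction of
$\eta$ to $\g'_\K$ is generic, hence regular. Let $\p\subseteq\g'_\K$ be a solvable
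polarization of it.

The identity $\eta([x,de(\eta)])=\chi(x)e(\eta)$ gives $\g_\eta\subseteq\g'_\K$. So
if $\chi\ne0$, the form $\eta([\ ,\ ])$ has rank $2m-2$ on the hyperplane
$\g'_\K$. In all cases $\dim\p=m+\ell$, and $\p$ is a polarization of $\eta$.

For $\nu$ in the affine space $E=\eta+\p^\perp$ we have
$\p\cdot\nu\subseteq\p^\perp$. Equality holds at $\eta$, hence on a dense open
subset of $E$. As $\p$ kills $e$, the function $e$ is constant on $E$, with value
$e(\eta)\neq0$. Therefore $E\subseteq\Omega(\K)$.

Now fix $x\in\p$, and let $x_s\in\tg_\K$ be its semisimple part. On $\g_\K$ and on
$\g_\K^*$ it acts as a polynomial in $x$ without constant term. Let $\nu$ be the
projection of $\eta$ to the kernel of $x_s$, along its image. Then $\eta-\nu$ is a
combination of the vectors $x^j\cdot\eta$ with $j\ge1$, so $\nu\in E$. Hence $\nu$
is regular and $\p$ is a polarization of it. The form $\nu([\ ,\ ])$ then gives an
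$x_s$--equivariant isomorphism $\p/\g_\nu\cong(\g_\K/\p)^*$.

We claim that $x_s$ kills $\g_\nu$. For every $\xi\in\g_\K^*$ we have
$x_s\cdot\xi\in\tg_\K\cdot\nu$. Otherwise $\tg_\K\cdot(\nu+\varepsilon\xi)$, which
contains $x_s\cdot\xi$ if $\varepsilon\neq0$, would have larger dimension than
$\tg_\K\cdot\nu$ for general $\varepsilon$. Moreover
$x_s\cdot(\tg_\K\cdot\nu)=[x_s,\tg_\K]\cdot\nu\subseteq\g_\K\cdot\nu$. So $x_s$ is
nilpotent on $\g_\K^*/\g_\K\cdot\nu=\g_\nu^*$, and the claim follows. Thus
\[ \det(\lambda-x\,|\,\p)=\lambda^\ell\det(\lambda+x\,|\,\g_\K/\p)
   \qquad\text{for all }x\in\p. \]
Comparing the linear factors of the two sides proves the lemma.
\end{proof}

\subsection{A family of formal homogeneous spaces}\label{family}

We let $\eta$ and $\p$ move across the coadjoint orbits. Choose
$\zeta_1,\dots,\zeta_\ell\in\g_\K^*$ which restrict to a basis of $\g_\eta^*$, and
put
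\[ R=\K[[b^1,\dots,b^\ell]],\qquad \g_R=\g\otimes_\Bbbk R,\qquad
   \eta_R=\eta+{\textstyle\sum_j}\,b^j\zeta_j . \]
Evaluation at $\eta_R$ is a map of $\Bbbk$--algebras $\Bbbk(\g^*)\to R$. By
Hensel's lemma it extends to a map $\tau\colon\K\to R$ which is the identity
modulo the $b^j$. Then $\p_R=\p\otimes_{\K,\tau}R$ is a Lie subalgebra and a direct
summand of $\g_R$. It reduces to $\p$ at $b=0$, and $\eta_R$ is a character of it.
By Lie's theorem and base change, $\g_R/\p_R$ and $\p_R$ are filtered by free
$\p_R$--modules of rank one over $R$, whose characters are related as in Lemma
\ref{pol}. We have no further use for $\tau$; from now on $\K\subset R$ and
$\g_\K\subset\g_R$ are the obvious inclusions.

For a $\p_R$--module $W$, free of finite rank over $R$, consider the coinduced
$\g_R$--module
\[ \cE(W)=\operatorname{Hom}_{U(\p_R)}\big(U(\g_R),W\big). \]
We recall some consequences of the PBW theorem (cf.~\cite{Bl}). The coproduct of
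$U(\g_R)$ makes $\cO=\cE(R)$ an algebra, isomorphic to $R[[y^1,\dots,y^m]]$, in
which setting $y=0$ is evaluation at $1$. Each $x\in\g_R$ acts on $\cO$ by a vector
field $X_x=\sum_iX_x^i\partial_i$, where $\partial_i=\partial/\partial y^i$. The
map $x\mapsto X_x|_{y=0}$ identifies $\g_R/\p_R$ with $\bigoplus_iR\,\partial_i$.
The functor $\cE$ is exact. Finally, $\cE(W)$ is an {\sl equivariant bundle}, that
is, a free $\cO$--module of finite rank with a compatible action of $\g_R$, and
its fibre at $y=0$ is $W$.

Conversely, an equivariant bundle with fibre $W$ maps to $\cE(W)$ by adjunction,
and this map is an isomorphism by Nakayama's lemma. In particular, if
$\Theta=\bigoplus_i\cO\,\partial_i$, then
\begin{equation}\label{bundles}
 \cE(\g_R/\p_R)\cong\Theta,\qquad \cE(\g_R)\cong\cO\otimes\g,\qquad
 \cE(W^*)\cong\cE(W)^* .
\end{equation}

Let $\phi$ generate the line bundle attached to the character $\eta_R$, and write
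$x\cdot\phi=\varphi_x\phi$ with $\varphi_x\in\cO$. Then
\begin{equation}\label{phi}
 \varphi_{[x,x']}=X_x(\varphi_{x'})-X_{x'}(\varphi_x),\qquad
 \varphi_x|_{y=0}=\eta_R(x).
\end{equation}
The second identity is automatic for $x\in\p_R$. We arrange it for all $x$ by
multiplying $\phi$ by a suitable $1+\sum r_iy^i$ with $r_i\in R$.

\begin{lemma}\label{etale}
For $x\in\g_\K$, put $\Phi_x=\varphi_x-\eta(x)+\sum_iX_x^i\,p_i\in\K[[y,b,p]]$,
where $p_1,\dots,p_m$ are new variables. Then $\Phi_x$ has no constant term, and
taking its linear part is an isomorphism from $\g_\K$ to the space of linear forms
in $y,b,p$.
\end{lemma}

\begin{proof}
The constant term vanishes by \eqref{phi}. Both spaces have dimension $2m+\ell$,
so we check injectivity. Suppose the linear part of $\Phi_x$ is zero. Then $X_x$
and all $\partial_i\varphi_x$ vanish at the origin. Evaluating the first identity
of \eqref{phi} there, we get $\eta([x,x'])=0$ for all $x'$, so $x\in\g_\eta$. The
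coefficient of $b^j$ is $\zeta_j(x)$, hence $x=0$.
\end{proof}

\subsection{Remarks}

{\it (a)} Lemma \ref{semi} is known: see Charbonnel \cite{Ch} for the generic
coadjoint orbits, and Moeglin \cite{Moe} for its counterpart in $U(\g)$.

{\it (b)} The regularity of all points of $\eta+\p^\perp$ is Pukanszky's
condition. Solvable polarizations satisfying it belong to Duflo's theory
\cite{Du}, and the dimension argument in the proof of Lemma \ref{pol} is that of
Duflo and Vergne \cite{DV}. We gave proofs in order to have the precise statement
on weights, for $\g$ not necessarily algebraic. \quad$\diamondsuit$

\section{The quantum setting}

\subsection{The existence problem}

We give $U(\g)$ the PBW filtration, so that $\gr U(\g)=S(\g)$.

\begin{definition}
Let $\cA$ be a graded subalgebra of $S(\g)$. A {\sl lift\/} of $\cA$ is a
commutative subalgebra $\cQ\subseteq U(\g)$ with $\gr\cQ\supseteq\cA$. The lift is
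{\sl exact\/} if $\gr\cQ=\cA$.
\end{definition}

Thus $\cA$ has a lift if and only if its homogeneous generators are the symbols
of pairwise commuting elements. Vinberg's problem asks for a lift of $\cA_\mu$,
and is often stated with exact lifts. For semisimple $\g$ and regular $\mu$ the
algebra $\cA_\mu$ is polynomial, and the next lemma shows that the two forms
agree.

\begin{lemma}\label{exact}
Suppose that $\cA$ is freely generated by homogeneous elements, or that it is a
maximal Poisson commutative subalgebra. If $\cA$ has a lift $\cQ$, then it has an
exact lift contained in $\cQ$.
\end{lemma}

\begin{proof}
In the first case, lift the free generators to $\cQ$. The monomials in these lifts
have linearly independent symbols, so they span an exact lift. In the second case,
$\gr\cQ$ is Poisson commutative and contains $\cA$, hence equals it.
\end{proof}

\subsection{Drinfeld's functor at a constant arc}\label{motiv}

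Let $F_\hbar$ quantize a formal Poisson group $G$, and let $J$ be its augmentation
ideal. Drinfeld's algebra $F_\hbar^\vee$ is the completion of
$\sum_n\hbar^{-n}J^n$. Let $\cC_\hbar\subseteq F_\hbar$ quantize a Poisson quotient
$G/H$. Ciccoli and Gavarini \cite{CG1,CG2} proved that
$\cC_\hbar^\triangledown=\sum_n\hbar^{-n}(\cC_\hbar\cap J)^n$ specializes to
$U\big(\mathrm{Lie}(H)^\perp\big)$. They also noted that $F_\hbar^\vee$ makes sense
for a quantized Poisson variety pointed by a zero-dimensional leaf.

A regular $\mu$ is seldom a leaf of $\g^*$. However, put $\g_-=t^{-1}\g[t^{-1}]$
and $x_n=xt^n$. The dual of $\g_-$ is the arc space $\g^*[[t]]$. The constant arc
$x_{-n}\mapsto\delta_{n,1}\,\mu(x)$ is a character of $\g_-$, hence a leaf. Quantize
the arc space by the algebra generated by the $\hbar x_{-n}$. Then $\hbar^{-1}J$
contains the elements
\[ x_{-n}-\hbar^{-1}\delta_{n,1}\,\mu(x), \]
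which satisfy the relations of $\g_-$. So Drinfeld's functor returns
$U(\g_-)[[\hbar]]$. In place of $\cC_\hbar$ we take the invariants of $\g[t]$. The
orbit of the constant arc has conormal space $t^{-1}\g_\mu[t^{-1}]$, and the
principle predicts that the rescaled invariants specialize to
$U(t^{-1}\g_\mu[t^{-1}])$.

This setting is outside the hypotheses of \cite{CG1,CG2}, so we shall define the
rescaled objects directly and prove the prediction. The grading of $\g_-$ allows us
to omit $\hbar$: below, a series $\sum v_j$ with $v_j$ of weight $j$ plays the role
of $\sum\hbar^jv_j$, and specializing means taking the term of lowest weight.

\subsection{The rescaled vacuum module}

Let $\kappa(x,x')=-\frac12\tr(\ad x\,\ad x')$ be the {\sl critical level}. In the
rescaled generators, the relations of the affine Lie algebra read
\begin{equation}\label{rel}
 [x_n,x'_k]=[x,x']_{n+k}+\delta_{n+k,-1}\,\mu([x,x'])
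            +n\,\delta_{n+k,0}\,\kappa(x,x') .
\end{equation}
The scalar terms vanish on $\g[t]$ and on $\g_-$. Inducing the trivial module of
$\g[t]$, we get a representation of \eqref{rel} on $V=U(\g_-)$. In it $\g_-$ acts by
left multiplication, and $x_n\cdot1=0$ for $n\geq0$.

Give $x_{-n}$ the {\sl weight\/} $n$. Then $V=\bigoplus_{j\ge0}V_j$ with each $V_j$
finite dimensional, and we put $\hV=\prod_jV_j$. For a subspace $L\subseteq\hV$,
let $\ini(L)\subseteq V$ be the span of the lowest weight terms of its elements.

For $n\ge0$, commuting $x_n$ to the right shows that it acts on $V$ as
$D_{x,n}+D^\mu_{x,n}$. Here $D_{x,n}$ does not depend on $\mu$ and lowers the weight
by $n$. The operator $D^\mu_{x,n}$ lowers the weight by $n+1$, and
\begin{equation}\label{Dmu}
 D^\mu_{x,n}\big(x^1_{-n_1}\cdots x^d_{-n_d}\big)=
 \sum\mu\big([\cdots[x,x^{i_1}],\dots,x^{i_r}]\big)
 \prod_{i\notin\{i_1,\dots,i_r\}}x^i_{-n_i}\,.
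\end{equation}
The sum is over $i_1<\dots<i_r$ with $n_{i_1}+\dots+n_{i_r}=n+1$, and the product
keeps its order. In particular the representation extends to $\hV$.

Put $W_j=\bigoplus_{n=0}^{j-1}\g^*\otimes V_{j-n-1}$. Letting $x$ and $n$ vary, we
get linear maps $D^\mu\colon V_j\to W_j$ and $D\colon V_{j-1}\to W_j$. A series
$v=\sum v_j$ is killed by $\g[t]$ if and only if
\begin{equation}\label{rec}
 D^\mu v_j=-D\,v_{j-1}\qquad\text{for all }j\geq1 .
\end{equation}

\begin{lemma}\label{kernel}
For every $\mu\in\g^*$, the kernel of $D^\mu$ in $V$ is
$V^\mu:=U\big(t^{-1}\g_\mu[t^{-1}]\big)$.
\end{lemma}

\begin{proof}
Every term of \eqref{Dmu} vanishes if all $x^i$ lie in $\g_\mu$, so $D^\mu$ kills
$V^\mu$. Conversely, let $D^\mu v=0$. The terms with $r=1$ show that the PBW symbol
of $v$ is killed by the derivations
$x'_{-k}\mapsto\delta_{k,n+1}\,\mu([x,x'])$ of $S(\g_-)$. Hence the symbol lies in
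$S(t^{-1}\g_\mu[t^{-1}])$. Subtract from $v$ an element of $V^\mu$ with the same
symbol, and use induction on the PBW degree.
\end{proof}

\subsection{Free fields}

In this subsection and the next we keep the notation of Subsection \ref{family}.
Consider the polynomial algebra
\[ M=\K\big[\,\gamma^I_n,\ \beta_{i,n}\ \big|\ 1\le I\le m+\ell,\ 1\le i\le m,\
   n\geq1\,\big], \]
where $\gamma_n^I$ and $\beta_{i,n}$ have weight $n$. Let $\hM$ be its completion for
the weight. We identify $(\gamma^1_1,\dots,\gamma_1^{m+\ell})$ with $(y,b)$ and
$\beta_{i,1}$ with $p_i$, so that $\cO\subseteq\K[[y,b,p]]\subseteq\hM$. Set
\[ \gamma^I(z)=\sum_{n\ge1}\Big(\gamma^I_nz^{n-1}
      -\frac{\partial}{\partial\beta_{I,n}}z^{-n}\Big),\qquad
   \beta_i(z)=\sum_{n\ge1}\Big(\beta_{i,n}z^{n-1}
      +\frac{\partial}{\partial\gamma^i_n}z^{-n}\Big), \]
omitting the derivatives in $\gamma^I(z)$ when $I>m$. These fields make $M$ a vertex
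algebra, namely a $\beta\gamma$--system tensored with a commutative vertex algebra
(see \cite{Fr}, Chapter 5). The field $\sum_rA_{(r)}z^{-r-1}$ of a monomial $A$ is
obtained by substituting $\partial_z^{n-1}\gamma^I(z)/(n-1)!$ for $\gamma^I_n$, and
likewise for $\beta_{i,n}$, and taking the normally ordered product. One has
$A_{(r)}1=0$ for $r\geq0$, and $1_{(r)}=\delta_{r,-1}$.

\begin{lemma}\label{weights}
(a) Each product $(A,v)\mapsto A_{(r)}v$ extends to a continuous bilinear map
$\hM\times\hM\to\hM$.

(b) Let $A\in\hM$ have no constant term, let
$\sum c_I\gamma_1^I+\sum c^i\beta_{i,1}$ be its component of weight one, and let
$n\ge1$. Then $A_{(-n)}$ raises the weight by at least $n$. Its part of weight
exactly $n$ is the multiplication by $\sum c_I\gamma_n^I+\sum c^i\beta_{i,n}$, plus
an operator which does not raise the polynomial degree.
\end{lemma}

\begin{proof}
Let $A$ be a monomial of weight $w$ and degree $d\leq w$. Each term of $A_{(r)}$ is a
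product of $d-a$ multiplications and $a$ derivatives, for some $a$. Counting powers
of $z$, we see that it raises the weight by $w-r-1-a$.

On a vector of weight $w'$ only the terms with $a\le\min(w,w')$ act. The result then
has weight at least $\max(w,w')-r-1$, which proves {\it (a)}.

Let $r=-n$ and $d\geq1$. Derivatives carry negative powers of $z$, so $a\le d-1$. The
weight is therefore raised by at least $n$, with equality only if $w=d=a+1$. In
that case the degree is raised by $2-d$, which is positive only for $d=1$. This
proves {\it (b)}.
\end{proof}

Let $\cO_t=\cO[t,t^{-1}]$. Let $\mathcal K$ be the space of one-forms in $y,b,t$ with
coefficients in $\cO_t$, modulo $d\cO_t$. For $g,g_I,X^i\in\cO$ we attach operators
on $\hM$ to one-forms and vector fields by
\[ \omega=t^n\Big(g\,dt+\sum g_I\,d\gamma_1^I\Big)\ \longmapsto\
   \widehat\omega=\Big(g+\sum g_I\gamma^I_2\Big)_{(n)},\qquad
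   u=t^n\sum X^i\partial_i\ \longmapsto\
   \widehat u=\Big(\sum X^i\beta_{i,1}\Big)_{(n)}. \]
Exact forms go to zero, because the residue of a derivative vanishes. So
$\widehat\omega$ is defined for $\omega\in\mathcal K$.

For square matrices $P,Q$ over $\cO_t$, put
$\langle P,Q\rangle=\tr(dP\cdot Q)\in\mathcal K$. For $u=\sum u^i\partial_i$, let
$\partial u=(\partial_ju^i)$ be its $m\times m$ Jacobian matrix and $L_u$ its Lie
derivative. Then
\begin{equation}\label{wick}
 [\widehat\omega,\widehat\omega']=0,\qquad
 [\widehat u,\widehat\omega]=\widehat{L_u\omega},\qquad
 [\widehat u,\widehat v]=\widehat{[u,v]}
     -\widehat{\langle\partial u,\partial v\rangle}.
\end{equation}
For polynomial coefficients these are the standard consequences of Wick's theorem
(\cite{Fr}, Chapter 5). Indeed, the only contractions are
$\beta_i(z)\gamma^i(w)\sim(z-w)^{-1}$ and $\gamma^i(z)\beta_i(w)\sim-(z-w)^{-1}$.
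Single contractions give the Lie derivative and the Lie bracket. A double
contraction occurs only for two vector fields $X,X'$. It equals
$-(z-w)^{-2}\sum\partial_jX^i(z)\,\partial_iX'^j(w)$, and gives the last term. The
general case of \eqref{wick} follows by Lemma \ref{weights}{\it (a)}.

\subsection{Cancellation of the anomaly}

The last term of \eqref{wick} obstructs the action of $\g_\K[t,t^{-1}]$ on $\hM$. For
flag varieties it was removed by Feigin and Frenkel, see \cite{Fr}. Gorbounov,
Malikov and Schechtman \cite{GMS} interpreted such obstructions as second Chern
characters. We follow their point of view, keeping track of the differentials
$db^j$, since our homogeneous space varies with $b$.

Take an equivariant bundle $\cE$ and a basis of it. Each $x\in\g_\K$ acts as
$X_x+A_x$, with $A_x$ a matrix over $\cO$. Extend $X$ and $A$ linearly in $t$ to
$\g_\K[t,t^{-1}]$. For $u,v$ in this Lie algebra,
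\begin{equation}\label{MC}
 A_{[u,v]}=X_u(A_v)-X_v(A_u)+[A_u,A_v].
\end{equation}
Define $c_\cE(u,v)=\langle A_u,A_v\rangle\in\mathcal K$. Given a linear map
$\theta\colon\g_\K\to\bigoplus_I\cO\,d\gamma_1^I$, extend it linearly in $t$ and put
\[ \delta\theta(u,v)=L_{X_u}\theta_v-L_{X_v}\theta_u-\theta_{[u,v]}\in\mathcal K. \]
We write $c\sim c'$ if $c-c'=\delta\theta$ for some such $\theta$.

\begin{lemma}\label{gauge}
Up to $\sim$, the form $c_\cE$ does not depend on the basis, is additive in short
exact sequences, and is unchanged by passing to the dual bundle.
\end{lemma}

\begin{proof}
A constant change of basis does not affect $c_\cE$. Any other change is a constant
one times $e^B$, where the entries of $B$ lie in the maximal ideal of $\cO$. Define
$A^s_u$ by $X_u+A^s_u=e^{-sB}(X_u+A_u)e^{sB}$. Its Taylor coefficients are
polynomials in $s$, and $\frac{d}{ds}A^s_u=X_u(B)+[A^s_u,B]$.

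The pairing $\langle\ ,\ \rangle$ is skew. Moreover the cyclic sum of
$\langle[P,Q],N\rangle$ is the class of $2\,d\tr(P[Q,N])$, which is zero. Hence
\[ \frac d{ds}\langle A^s_u,A^s_v\rangle=
   \langle X_u(B),A^s_v\rangle-\langle X_v(B),A^s_u\rangle
   -\big\langle B,[A^s_u,A^s_v]\big\rangle . \]
By \eqref{MC} and the Leibniz rule, the right-hand side is $\delta\theta^s(u,v)$ for
$\theta^s_x=\tr(dB\cdot A^s_x)$. Integrating from $s=0$ to $s=1$ gives the first
claim. For the second, use a basis adapted to the subbundle, in which the $A_u$ are
block triangular. For the third, note that the dual basis replaces $A_u$ by minus
its transpose.
\end{proof}

\begin{proposition}\label{wakimoto}
There are elements $J_x\in\hM$, linear in $x\in\g_\K$, with $J_x-\Phi_x$ of weight at
least two, such that $x_n\mapsto(J_x)_{(n)}$ is a representation of \eqref{rel} for
$\mu=\eta$.
\end{proposition}

\begin{proof}
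By Lemma \ref{pol} and \eqref{bundles}, the bundle $\Theta$ is filtered by $m$ line
bundles, and $\cE(\p_R)$ is filtered by their duals and $\ell$ trivial line bundles.
So $c_{\cE(\p_R)}\sim c_\Theta$ by Lemma \ref{gauge}. The exact sequence
\[ 0\longrightarrow\cE(\p_R)\longrightarrow\cO\otimes\g\longrightarrow\Theta
   \longrightarrow0 \]
then gives $2c_\Theta\sim c_{\cO\otimes\g}$. For the basis $\partial_i$ of $\Theta$ we
have $A_u=-\partial X_u$. For a constant basis of $\cO\otimes\g$ we have
$A_x=\ad x$. So there is a $\theta$ such that, for $u=xt^n$ and $v=x't^k$,
\[ \langle\partial X_u,\partial X_v\rangle
   =\delta\theta(u,v)-n\,\kappa(x,x')\,t^{n+k-1}dt . \]
Put $\rho(u)=\widehat{X_u}+\widehat{\theta_u}+\widehat{\varphi_u\,dt}$. By
\eqref{wick} and \eqref{phi},
\[ [\rho(u),\rho(v)]=\rho([u,v])+n\,\delta_{n+k,0}\,\kappa(x,x') . \]
Write $\theta_x=\sum\theta_{x,I}\,d\gamma^I_1$ and set
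$J_x=\Phi_x+\sum\theta_{x,I}\,\gamma_2^I$. Then
$(J_x)_{(n)}=\rho(xt^n)-\delta_{n,-1}\,\eta(x)$, and these operators satisfy
\eqref{rel}.
\end{proof}

\section{A Drinfeld-like functor on invariants and the quantum shift algebra}

\subsection{The main result}

Let $\Bbbk$ again be any field of characteristic zero. We use two continuous algebra
maps,
\[ \pi\colon\hV\to\widehat S(\g),\quad x_{-n}\mapsto\delta_{n,1}\,x,
   \qquad\qquad
   \ev\colon\hV\to U(\g)[[z^{-1}]],\quad x_{-n}\mapsto z^{-n}x . \]
The use of $\ev$ to pass from the affine algebra to $U(\g)$ is taken from
\cite{Ry,FFT}.

\begin{definition}
{\it (a)} $\Cd_\mu\subseteq\hV$ is the space of vectors killed by $\g[t]$ in the
representation \eqref{rel}, that is, the space of solutions of \eqref{rec}.

{\it (b)} The {\sl quantum shift algebra\/} $\cQ_\mu$ is the subalgebra of $U(\g)$
generated by the coefficients of the series $\ev(v)$, for $v\in\Cd_\mu$.
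\end{definition}

Neither definition involves a choice. Claim {\it (a)\/} below is the prediction of
Subsection \ref{motiv}.

\begin{theorem}\label{main}
Let $\g$ be a finite dimensional Lie algebra over a field of characteristic zero,
and let $\mu\in\g^*$ be regular.

(a) $\Cd_\mu$ is a commutative subalgebra of $\hV$, and
$\ini(\Cd_\mu)=U\big(t^{-1}\g_\mu[t^{-1}]\big)$.

(b) $\pi(\Cd_\mu)=\cC_\mu$.

(c) $\cQ_\mu$ is commutative, and $\gr\cQ_\mu\supseteq\cF_\mu\supseteq\cA_\mu$.

(d) Every graded subalgebra of $\cF_\mu$ which is freely generated by homogeneous
elements, or is maximal Poisson commutative in $S(\g)$, has an exact lift inside
$\cQ_\mu$.
\end{theorem}

\begin{proof}
{\sl First step: formal properties.} These hold for every $\mu$. The subspace
$\Cd_\mu$ is closed. If $v\in\Cd_\mu$, the universal property of an induced module
shows that $u\mapsto uv$ commutes with the representation \eqref{rel}. So this map
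preserves $\Cd_\mu$, which is therefore a subalgebra. By \eqref{rec} and Lemma
\ref{kernel},
\begin{equation}\label{upper}
 \ini(\Cd_\mu)\subseteq V^\mu .
\end{equation}

The rule $x_n\mapsto-n\,x_{n-1}$ respects \eqref{rel} as a derivation, and it
preserves $\g[t]$ and $\g_-$. It induces a derivation $T$ of the algebra $\hV$ with
$[T,x_n]=-n\,x_{n-1}$. Hence $T(\Cd_\mu)\subseteq\Cd_\mu$.

Finally, $x_0$ acts on $\hV$ as the derivation
$x'_{-n}\mapsto[x,x']_{-n}+\delta_{n,1}\,\mu([x,x'])$. The map $\pi$ intertwines it
with \eqref{clact}, so $\pi(\Cd_\mu)\subseteq\cC_\mu$.

\medskip\noindent
{\sl Second step: claim (a) at the generic point.} Assume that $\Bbbk$ is
algebraically closed, and consider $\g_\K$ with $\mu=\eta$. In the representation of
Proposition \ref{wakimoto}, the vector $1\in\hM$ is killed by $\g_\K[t]$. By Lemma
\ref{weights}{\it (b)}, $x_{-n}$ raises the weight by at least $n$. So the algebra
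$\hV_\K=\prod_j(V_j\otimes\K)$ acts on $\hM$, and
\[ \Psi\colon\hV_\K\longrightarrow\hM,\qquad v\longmapsto v\cdot1 , \]
is a map of representations which respects the weight filtrations.

Consider the induced map $\Psi_j\colon V_j\otimes\K\to M_j$ on the pieces of weight
$j$. Let $l_n(x)$ be the linear part of $\Phi_x$, with $\gamma^I_1,\beta_{i,1}$
replaced by $\gamma^I_n,\beta_{i,n}$. By Lemma \ref{weights}{\it (b)},
\[ \Psi_j\big(x^1_{-n_1}\cdots x^d_{-n_d}\big)=l_{n_1}(x^1)\cdots l_{n_d}(x^d)
   +(\text{terms of degree}<d). \]
By Lemma \ref{etale}, the $l_n(x)$ freely generate $M$ when $x$ runs over a basis. So
every $\Psi_j$ is bijective by the PBW theorem, and $\Psi$ is an isomorphism of
filtered spaces.

Let $\hZ\subseteq\hM$ be the algebra of series in the $\gamma^I_n$ with $I>m$. No
derivative in these variables occurs in our fields, so multiplication by an element
of $\hZ$ commutes with the representation. This has two consequences. First,
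$\g_\K[t]$ kills $\hZ$, so $\Psi^{-1}(\hZ)\subseteq\Cd_\eta$. Second, for
$v,v'\in\Psi^{-1}(\hZ)$,
\[ \Psi(vv')=v\cdot\Psi(v')=\Psi(v')\,(v\cdot1)=\Psi(v')\Psi(v), \]
so $\Psi^{-1}(\hZ)$ is commutative.

The algebra $\hZ$ has $\ell$ free generators in each positive weight. Hence
$\ini(\Psi^{-1}(\hZ))$ and $V^\eta$ have the same dimension in each weight. By
\eqref{upper}, the closed subspaces $\Psi^{-1}(\hZ)\subseteq\Cd_\eta$ both have initial
space $V^\eta$. They therefore coincide, and {\it (a)\/} holds for $\eta$.

\medskip\noindent
{\sl Third step: claim (a) at a regular point.} Keep $\Bbbk$ algebraically closed,
let $\mu\in\g^*$ be regular, and let $\mathcal R\subset\K$ be the local ring of $\g^*$
at $\mu$. By \eqref{Dmu}, the entries of $D^\eta$ are linear functions on $\g^*$,
whose values at $\mu$ are the entries of $D^\mu$.

Choose a complement $C_j$ to $V^\mu_j$ in $V_j$. By Lemma \ref{kernel}, $D^\mu$ is
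injective on $C_j$. Consequently
\begin{equation}\label{split}
 D^\eta\colon C_j\otimes\mathcal R\longrightarrow W_j\otimes\mathcal R
 \quad\text{has an $\mathcal R$--linear left inverse.}
\end{equation}
In particular $C_j\otimes\K$ meets $V_j^\eta=\ker D^\eta$ trivially. Since $\mu$ is
regular, $\dim V^\eta_j=\dim V_j^\mu$, and so
$V_j\otimes\K=V^\eta_j\oplus(C_j\otimes\K)$.

Let $u\in V^\mu_i$. As $\ini(\Cd_\eta)=V^\eta$, successive approximation gives an
element
\[ \widetilde u=u+\sum_{j\geq i}c_j\ \in\ \Cd_\eta,\qquad c_j\in C_j\otimes\K . \]
We claim that $c_j\in C_j\otimes\mathcal R$ for all $j$. If this holds in all weights
less than $j$, then \eqref{rec} gives $D^\eta c_j\in W_j\otimes\mathcal R$. The left
inverse in \eqref{split} then proves it for $j$.

We may thus evaluate $\widetilde u$ at $\mu$. The result $\widetilde u(\mu)$ satisfies
\eqref{rec} for $\mu$, so it lies in $\Cd_\mu$. Its component of weight $i$ is
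$u+c_i(\mu)$, and \eqref{upper} forces $c_i(\mu)=0$. This proves
$\ini(\Cd_\mu)=V^\mu$. It also shows that the elements $\widetilde u(\mu)$ span a dense
subspace of $\Cd_\mu$. They commute with each other, because the elements
$\widetilde u$ do.

If $\Bbbk$ is not algebraically closed, apply this over its algebraic closure, with
$u$ and the $C_j$ defined over $\Bbbk$. By \eqref{upper}, $\widetilde u(\mu)$ is the
only solution of \eqref{rec} which differs from $u$ by a series with components in
the $C_j$. So it is Galois invariant, and has coefficients in $\Bbbk$. This completes
the proof of {\it (a)}.

\medskip\noindent
{\sl Fourth step: claim (b).} Let $f\in\cC_\mu$ have lowest term $f_j$, of degree $j$.
Then $f_j\in S^j(\g_\mu)$, so $f_j=\pi(u)$ for some $u\in V_j^\mu$. By {\it (a)}, $u$ is
the lowest term of some $v\in\Cd_\mu$. The series $f-\pi(v)$ lies in $\cC_\mu$ and
starts in degree greater than $j$. Iterating, we get a convergent series in
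$\Cd_\mu$ whose image is $f$.

\medskip\noindent
{\sl Last step: claims (c) and (d).} Let $v,v'\in\Cd_\mu$, and write
$\ev(v)=\sum a_jz^{-j}$ and $\ev(v')=\sum a'_jz^{-j}$. We have
$\ev\circ\,T=-\partial_z\circ\ev$. Moreover $[T^rv,v']=0$ for all $r\ge0$, by the first
step and {\it (a)}. Apply $\ev$ and take the coefficient of $z^{-N-r}$. This gives
\[ \sum_{j=0}^N j(j+1)\cdots(j+r-1)\,[a_j,a'_{N-j}]=0\qquad(N,r\geq0). \]
As $r$ varies, the coefficients span all polynomial functions of $j$. So each
commutator $[a_j,a'_{N-j}]$ vanishes, and $\cQ_\mu$ is commutative.

A monomial of weight $j$ in $V$ has at most $j$ factors. It has exactly $j$ only when
all of them are of the form $x_{-1}$. Hence $a_j$ has PBW degree at most $j$, and its
class in $S^j(\g)$ is the component of degree $j$ of $\pi(v)$. By {\it (b)}, the
algebra $\gr\cQ_\mu$ contains all generators of $\cF_\mu$. This proves {\it (c)}, and
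{\it (d)\/} follows from Lemma \ref{exact}.
\end{proof}

\subsection{Remarks}

{\it (a)} The substitution $x_{-n}\mapsto x_{-n}+\delta_{n,1}\,\mu(x)$ identifies the
centre of the critical affine vertex algebra with $\Cd_\mu\cap V$. So for semisimple
$\g$ the algebra $\cQ_\mu$ contains that of \cite{Ry,FFT}. The new freedom is to allow
solutions of \eqref{rec} which do not terminate.

{\it (b)} Let $\Bbbk$ be algebraically closed, and suppose that the singular points
have codimension at least two in $\g^*$. By Bolsinov's criterion (see \cite{BZ}),
$\cF_\mu$ then has transcendence degree $m+\ell$, the maximum for a Poisson
commutative subalgebra. So $\cQ_\mu$ is a complete quantum integrable system, and
$\gr\cQ_\mu$ is algebraic over $\cF_\mu$.

{\it (c)} Suppose in addition that $\g$ is algebraic and has $\ell$ algebraically
independent homogeneous invariants whose degrees add up to $m+\ell$. Panyushev and
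Yakimova \cite{PY} showed that $\cA_\mu$ is then polynomial for every regular $\mu$.
By Theorem \ref{main}{\it (d)}, it has an exact lift for every Lie algebra in this
class. \quad$\diamondsuit$

\section{Generalizations and effectiveness}

\subsection{Shifts of semi-invariants}

Let $\Bbbk$ be algebraically closed, and let $\g'$ be the common kernel of the
characters of all semi-invariants in $S(\g)$. It is well known that the
semi-invariants lie in $S(\g')^{\g'}$. Indeed, for irreducible ones $e,e'$ with
characters $\chi,\chi'$, the identity
$\{e',e\}=e\,\partial_\chi e'=-e'\,\partial_{\chi'}e$ forces $\partial_\chi e'=0$.

Suppose that $\mu|_{\g'}$ is regular. Theorem \ref{main}, applied to $\g'$, then shows
that the shifts along $\mu$ of all semi-invariants of $\g$ lift to commuting elements
of $U(\g)$.

\subsection{Gaudin models for arbitrary Lie algebras}

Fix $z_1,\dots,z_k\in\Bbbk$ and a regular $\mu$. Let
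$U_\hbar\subseteq U(\g^{\oplus k})[\hbar]$ be the Rees algebra of the PBW filtration,
so that $U_\hbar/\hbar U_\hbar=S(\g^{\oplus k})$. Expanding at $z=\infty$, replace
$\ev$ by the continuous algebra map
\[ \hV\longrightarrow U_\hbar[[z^{-1}]],\qquad
   x_{-n}\longmapsto\hbar^n\sum_{a=1}^k\frac{x^{(a)}}{(z-z_a)^{n}}\,. \]
It carries $T$ to $-\hbar\,\partial_z$, and modulo $\hbar U_\hbar$ it factors through
$\pi$. As $U_\hbar$ has no $\hbar$--torsion, the last step of the proof applies
unchanged. Hence the coefficients in $z^{-1}$ of all the classical Gaudin
Hamiltonians
\[ f\Big(\mu+\sum_{a=1}^k\frac{\xi_a}{z-z_a}\Big),\qquad
   f\text{ a formal invariant at }\mu, \]
lift to pairwise commuting elements of $U_\hbar$.

\subsection{Computations}

Polarizations and free fields serve only to prove that \eqref{rec} can be solved. To
compute the lifts, one solves this finite linear system for $j=1,2,\dots$ in turn. No
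choice leads to a dead end: two solutions for $v_j$ differ by an element of $V^\mu_j$,
and every such element starts a full solution by Theorem \ref{main}{\it (a)}.

We work out the first non-trivial step. Fix a basis $x^a$ of $\g$, and take
\[ f=h+\tfrac12{\textstyle\sum}\,f_{ab}\,x^ax^b+\cdots\ \in\cC_\mu,
   \qquad h\in\g_\mu,\quad f_{ab}=f_{ba}. \]
Invariance in degree one says that $[x,h]+\sum f_{ab}\,\mu([x,x^a])\,x^b=0$ for all
$x$. Replace $x$ by $[x,x^b]$, take the coefficient of $x^b$ and sum over $b$. This
gives
\[ {\textstyle\sum}\,f_{ab}\,\mu\big([[x,x^a],x^b]\big)=\tr(\ad x\,\ad h). \]
An element $v\in\Cd_\mu$ with $\pi(v)=f$ has $v_1=h_{-1}$ and
$v_2=\frac12\sum f_{ab}\,x^a_{-1}x^b_{-1}+h'_{-2}$, for some $h'\in\g$. The part of
\eqref{rec} with $j=2$ and $n=1$ becomes
\[ \tfrac12\tr(\ad x\,\ad h)+\kappa(x,h)+\mu([x,h'])=0\qquad(x\in\g). \]
The first two terms cancel, which is a direct check on the value of the critical
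level. What remains says that $h'\in\g_\mu$. Now $\g_\mu\subseteq\cQ_\mu$ by Theorem
\ref{main}{\it (a)}, so the element $\sum f_{ab}\,x^ax^b$ of $U(\g)$ lies in $\cQ_\mu$.

Thus, for any Lie algebra, the symmetrized Hessians of the invariants at a regular
point commute with each other in $U(\g)$. For semisimple $\g$ and regular semisimple
$\mu$, these are the quadratic elements found by Vinberg \cite{Vi}.

\end{document}
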